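# Parallel Time in Zero-Sum Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lower bounds for approximately solving zero-sum games usually count queries to an unknown payoff matrix. They leave open how fast a game can be solved by a parallel computer that holds the whole matrix. We show that, with polynomial work, the optimal exponent of $1/\epsilon$ in the parallel time is exactly $2/3$, unless every small-memory computation has a polynomial parallel speedup. Such a speedup would break time-lock puzzles based on repeated squaring. The lower bound comes from an unconditional reduction. For any fixed $\gamma>0$, it turns a $T$-step computation on $S$ bits into a polynomial-size matrix game whose value is either $0$ or at least $T^{-3/2-\gamma}/\mathrm{poly}(S)$, according to the output. Under the same hypothesis, the reduction shows that the known exponents for linear separation ($2/3$) and box-simplex games ($1$) are optimal.

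## 1 Introduction

Most algorithms for large zero-sum games are iterative. Each iteration parallelizes well, but it must wait for the previous one. Multiplicative weights reaches accuracy $\epsilon$ in $\tilde O(\epsilon^{-2})$ iterations (Grigoriadis and Khachiyan, 1995). Accelerated and optimistic methods take $\tilde O(\epsilon^{-1})$ (Nemirovski, 2004; Nesterov, 2005; Rakhlin and Sridharan, 2013). Recently, the number of matrix-vector queries was settled at $\tilde\Theta(\epsilon^{-2/3})$ (Kornowski and Shamir, 2025; Karmarkar et al., 2026a).

An algorithm that is given the payoff matrix is not restricted to such queries. It can square or invert the matrix in polylogarithmic parallel time. For linear systems this removes the need for a long sequence of iterations altogether (Csanky, 1976), and query lower bounds do not exclude a similar shortcut for games. *How much parallel time does it take to solve an explicit zero-sum game to accuracy $\epsilon$?* We determine the exponent of $1/\epsilon$ under a standard sequentiality assumption.

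### 1.1 Overview of Our Results

Our main contribution is a reduction that makes a game simulate $T$ steps of a small-memory computation at accuracy about $T^{-3/2}$ (Theorem 3.1). An algorithm for matrix games with polynomial work and depth $\tilde O(\epsilon^{-2/3+c})$, for any $c>0$, would therefore give a polynomial speedup for all such computations (Theorem 3.2). The algorithm may be randomized and may use the matrix in any way.

We complement this with a short proof that depth $\tilde O(\epsilon^{-2/3})$ is attainable with polynomial work (Theorem 3.3). The same reduction gives lower bounds that match published algorithms in two other geometries (Theorem 3.4).

**Table 1.** Depth with polynomial work. Under Hypothesis 2.2, none of these exponents can be lowered.

| Problem | Depth | Algorithm | Lower bound |
|---|---|---|---|
| Matrix games | $\tilde O(\epsilon^{-2/3})$ | Theorem 3.3 | Theorem 3.2 |
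| Linear separation with margin $\epsilon$ | $\tilde O(\epsilon^{-2/3})$ | Karmarkar et al. (2026b) | Theorem 3.4 |
| Box-simplex games | $\tilde O(\epsilon^{-1})$ | Sherman (2017); Jambulapati and Tian (2023) | Theorem 3.4 |

### 1.2 Related Work

The closest quantitative results concern matrix-vector queries. Kornowski and Shamir (2025) proved an $\tilde\Omega(\epsilon^{-2/3})$ lower bound for deterministic algorithms, and Wu and Fang (2026) obtained the same exponent for randomized ones. Karmarkar et al. (2026a) matched it and left parallel depth open. They later achieved depth $\tilde O(\epsilon^{-2/3})$ for linear separation and asked about zero-sum games (Karmarkar et al., 2026b). The parallel lower bounds of Nemirovski (1994) and Diakonikolas and Guzmán (2020) also rely on hiding the instance behind an oracle.

For explicit instances, linear programming is P-hard (Dobkin et al., 1979), even with nonnegative data (Trevisan and Xhafa, 1998). These reductions need exponentially small error, because an error can double at each gate. Error-correcting codes prevent this growth. Feige and Kilian (1997) used bisection over an encoded computation to capture EXP by refereed games. Kalai et al. (2016) used the no-signaling proofs of Kalai et al. (2014) to prove hardness of approximating linear programs over a fixed polytope. Applied to a $T$-step computation, both constructions have quasi-polynomial size, and neither gives an exponent of $1/\epsilon$ for polynomial-work algorithms.

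Our reduction borrows several ideas. Searching an encoded computation for a faulty step is from Feige and Kilian (1997), and reasoning about locally consistent distributions over an encoded computation is from Kalai et al. (2014). We also use low-degree extensions (Babai et al., 1991), the coordinate-by-coordinate argument of Lund et al. (1992), and the linearization of Sherali and Adams (1990). The new part is a soundness argument with nearly linearly many steps, each involving only $O(\log T)$ bits.

Finally, reductions that limit polynomial parallel speedups go back to strict P-completeness (Condon, 1994). Ephraim et al. (2020) used delay functions to obtain depth-hard instances of general Nash equilibrium.

## 2 Our Setup: Games and Parallel Algorithms

**Notation.** We write $[k]=\{1,\dots,k\}$, and $\Delta$ for a probability simplex of the appropriate dimension. The bit length of an input is $n$. The notation $\tilde O(\cdot)$ hides powers of $\log(n/\epsilon)$.

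**Matrix games.** A *matrix game* is a rational matrix $\mathbf A$ with entries in $[-1,1]$. Its *value* is $\min_{x\in\Delta}\max_{y\in\Delta}y^\top\mathbf Ax$. A pair $(x,y)$ is an *$\epsilon$-equilibrium* if $\max_i(\mathbf Ax)_i-\min_j(\mathbf A^\top y)_j\le\epsilon$. Such a pair determines the value within $\epsilon$.

**Parallel algorithms.** An algorithm is a logspace-uniform family of Boolean circuits of fan-in two. It may use random bits and fail with probability $1/3$. Its *work* is its size, and its *depth* is its parallel time. Polynomial work means $\mathrm{poly}(n/\epsilon)$. Recall that logspace computations have polynomial work and polylogarithmic depth.

**Sequential computation.** If $\mathrm P=\mathrm{NC}$, games can be solved exactly in polylogarithmic depth, so a lower bound must rest on some assumption. Ours concerns the following model.

**Definition 2.1 (Program).** A *program* of length $T$ with $S\le T$ registers consists of $S$ initial bits and $T$ instructions. Instruction $t$ writes the NAND of registers $a_t^1$ and $a_t^2$ into register $a_t^3$. The program *accepts* if a designated register $o$ holds $1$ at the end.

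**Hypothesis 2.2 (Sequentiality).** There is no $\delta>0$ for which acceptance of programs of length $T$ with at most $T^\delta$ registers can be decided with work $\mathrm{poly}(T)$ and depth $O(T^{1-\delta})$.

This is a worst-case form of the assumption behind time-lock puzzles and iterated sequential functions (Rivest et al., 1996; Boneh et al., 2018). Iterating a circuit of size $s$ for $k$ rounds is a program of length $O(ks)$ with $O(s)$ registers. If the hypothesis failed, then for $k\ge s^{2/\delta}$ the result could be computed in depth $O(k^{1-\delta/2})$ with polynomial work. This would apply to squaring modulo an RSA modulus and to every iterated hash function.

## 3 How Long It Takes to Solve a Game

We begin with the lower bound for matrix games (Section 3.1). We then show that it is tight (Section 3.2) and turn to other geometries (Section 3.3).

### 3.1 Matrix Games

The following reduction needs no assumption. The proofs for this subsection are in Appendix A.

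**Theorem 3.1 (Informal; Detailed Version in Theorem A.6 and Corollary A.7).** *Fix $\gamma>0$. A program can be transformed in logarithmic space into a matrix game. The value is $0$ if the program accepts, and at least $T^{-3/2-\gamma}/\mathrm{poly}(S)$ otherwise.*

Our main theorem follows by taking $S$ to be a small power of $T$.

**Theorem 3.2.** *Assume Hypothesis 2.2. For every $c\in(0,2/3)$ there is $\delta>0$ such that no algorithm with polynomial work and depth $O(n^\delta\epsilon^{-2/3+c})$ approximates the value of every matrix game within $\epsilon$.*

**Where the exponent comes from.** The minimizing player spreads her probability over about $T$ local descriptions of an accepting run, which costs a factor $1/T$. If the program rejects, these descriptions must be inconsistent. We show that the inconsistency appears in a set of only about $T$ equations, although there are many more. Measuring it in the Euclidean norm then costs a factor $1/\sqrt T$, and a Hadamard matrix lets the other player collect that norm.

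**Finding the faulty step.** We encode the memory at each time as a polynomial. A false claim about the memory remains false at a random point, except with some probability $\eta$. Summing this error over all steps would require $\eta<1/T$. That needs at least $T$ evaluation points per step, which would ruin the exponent.

Instead, we search for a step at which the claim at a random point turns from true to false. The search inspects only polylogarithmically many times, but it chooses them using that same point. To handle this dependence, we run three independent searches. While they agree, any one of them identifies the times being inspected, and the other two are still random. So all three are likely to reach the same step, where they expose a violated instruction (Lemma A.4).

Recording the path of a search explicitly would make the game superpolynomial in size. We compress it with fingerprints whose evaluation points are mostly supplied by the path itself, so that they need little extra randomness (Lemma A.3).

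### 3.2 A Matching Algorithm

**Theorem 3.3.** *An $\epsilon$-equilibrium of a matrix game can be computed deterministically with polynomial work and depth $\tilde O(\epsilon^{-2/3})$.*

The proof, in Appendix B, uses proximal steps of adaptive length, as in Monteiro and Svaiter (2012) and Karmarkar et al. (2026a). The squared movements of the iterates have a bounded sum, as in the path-length bounds for optimistic dynamics (Anagnostides et al., 2022; Harris et al., 2023). A step with small movement can be computed from a warm start with a few linear solves. We make no attempt to optimize the work.

### 3.3 Linear Separation and Box-Simplex Games

In *linear separation with margin $\epsilon$*, we are given vectors $u_j$ in the Euclidean unit ball (data points multiplied by their labels). Some unit vector has inner product at least $\epsilon$ with all of them. The goal is to find $w$ with $\langle w,u_j\rangle>0$ for every $j$.

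A *box-simplex game* is the problem $\min_{x\in\Delta}\max_{\|y\|_\infty\le1}y^\top\mathbf Ux$, where every column of $\mathbf U$ has $\ell_1$-norm at most $1$.

**Theorem 3.4.** *Assume Hypothesis 2.2. For every $c\in(0,2/3)$ there is $\delta>0$ such that no algorithm with polynomial work*

1. *solves linear separation with margin $\epsilon$ in depth $O(n^\delta\epsilon^{-2/3+c})$, or*
2. *approximates the value of box-simplex games within $\epsilon$ in depth $O(n^\delta\epsilon^{-1+c})$.*

The proof is in Appendix C. The first part concerns algorithms that return a separator. It does not cover learners that return other kinds of hypotheses.

## 4 Conclusions and Future Research

Under the sequentiality hypothesis, full access to the payoff matrix and polynomially many processors do not improve on the exponent $2/3$ known from query complexity.

Our hard games have size $T^{O(1/\gamma)}$, and it would be interesting to know how small they can be. Another question is whether extensive-form games of polynomial size can simulate arbitrary programs at *constant* accuracy.

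## A Proofs from Section 3.1: Matrix Games

We first describe an accepting run by local rules. We then derive a short contradiction from inequalities that these rules satisfy when the program rejects. Finally, we turn that contradiction into a game.

### A.1 Encoding the Computation

**Parameters.** Fix an integer $g\ge1$. Throughout this appendix, $g$ is constant and the length $T_0$ of the program is sufficiently large in terms of $g$. Let
$$\ell=\lceil\log_2T_0\rceil,\qquad b=\lceil\sqrt\ell\,\rceil,\qquad R=2b^4 .$$
Let $J$ be the least integer with $b^{gJ}\ge T_0$, and put $D=gJ$. Pad the program to length $T=b^D\le b^gT_0$ with instructions that write to one extra register, which we count in $S$.

Let $m$ be the least positive integer with $b^m\ge S$. Let $q$ be a prime in $[b^{g+7},2b^{g+7}]$, and put $\eta=mb/q$. Then
$$D=O(\ell/\log\ell),\qquad \max\{D+1,m\}\le b^2,\qquad \eta\le b^{-5}.$$

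Call a quantity *small* if it is at most $T^{C_0/g}S^{C_0g}$ for some constant $C_0$ independent of $g$. Any quantity of order $T^{o(1)}$ is small. So are $R^J\le T^{5/g}$ and $q^m\le(bS)^{g+8}$, and so is a product of an absolute constant number of small quantities.

**The memory.** Let $\mathbb F=\mathbb F_q$, and identify the registers with distinct points of the grid $\{0,\dots,b-1\}^m$. Let $X_t:\mathbb F^m\to\mathbb F$ be the polynomial of individual degree less than $b$ that equals the register contents after step $t$ and vanishes on the rest of the grid. If $\chi_a$ is the Lagrange basis polynomial of the grid point $a$, then
$$X_t(r)=X_{t-1}(r)+\chi_{a_t^3}(r)\big(1-X_{t-1}(a_t^1)X_{t-1}(a_t^2)-X_{t-1}(a_t^3)\big).\tag{1}$$

**The search tree.** Take the complete $b$-ary tree of depth $D$. Each node $v$ has a time interval $[s(v),e(v)]$. The root has $[0,T]$, and children divide their parent's interval equally from left to right. The leaves are thus the intervals $[t-1,t]$.

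A *hub* is a node whose depth is a multiple of $g$. The *successors* of a non-leaf hub $u$ are the $b^g$ hubs that lie $g$ levels below it. For a successor $z$ of $u$, let $\mathrm{path}(z)$ be the $g$ nodes on the path from $u$ to $z$, excluding $u$. Number the successors of $u$ from $0$, and for $\rho\in[R]$ let $\iota(z,\rho)\in\mathbb F$ be $R$ times the number of $z$, plus $\rho$. For fixed $u$ these elements are distinct, since $b^gR<q$.

**Atoms.** An *atom* is a name with a *true value* in $\mathbb F$. There are two kinds.

- A *cell* $(t,r)$, for $0\le t\le T$ and $r\in\mathbb F^m$, has true value $X_t(r)$.
- A *fingerprint* $(y,z,\rho,r)$ is indexed by a non-root hub $z$, a node $y\in\mathrm{path}(z)$, an index $\rho\in[R]$, and a point $r\in\mathbb F^m$. We say that it *belongs to* $z$. If $y_1,\dots,y_k$ are the siblings to the left of $y$, its true value is
$$\sum_{i=1}^kX_{e(y_i)}(r)\,\iota(z,\rho)^{i-1}.\tag{2}$$

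Each atom $\alpha$ has a Boolean variable $Z_\alpha$, and we write $\bar Z_\alpha=1-Z_\alpha$. The *pattern* of an assignment of field values to atoms sets $Z_\alpha=1$ exactly when $\alpha$ receives its true value. For a non-root node $y$ with left siblings $y_1,\dots,y_k$, let
$$L_y(r)=\prod_{i=1}^kZ_{e(y_i),r}.$$

**Rules and axioms.** A *rule* consists of a set of atoms and a set of *allowed* assignments to them. With each rule we associate polynomials in the Boolean variables, called its *axioms*.

1. *Line rule*, for a time $t$ and an axis-parallel line $\mathcal L\subseteq\mathbb F^m$. The values of the cells $(t,p)$, $p\in\mathcal L$, must form a univariate polynomial of degree less than $b$. The axioms are
$$\bar Z_{t,p}\Big(b-\sum_{p'\in\mathcal L}Z_{t,p'}\Big),\qquad p\in\mathcal L.$$
2. *Fingerprint rule*, for a non-root node $y$ and a point $r$. The values of the cells $(e(y_i),r)$ and of all fingerprints $(y,z,\rho,r)$ must be related as in (2). The axioms are
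$$-L_y(r)\bar Z_{y,z,\rho,r}\quad\text{for each }(z,\rho),\qquad\text{and}\qquad(1-L_y(r))\Big(b-\sum_{z,\rho}Z_{y,z,\rho,r}\Big).$$
3. *Gate rule*, for a step $t$ and a point $r$. The values of the cells in (1) must satisfy that equation. The axiom is
$$-\bar Z_{t,r}Z_{t-1,r}\prod_{i=1}^3Z_{t-1,a_t^i}.$$
4. *Input rule*, for a point $r$. The cell $(0,r)$ must have value $X_0(r)$. The axiom is $-\bar Z_{0,r}$.
5. *Output rule.* The cell $(T,o)$ must have value $1$. The axiom is $-Z_{T,o}$.
6. *Empty rule.* It has no atoms, and its axiom is the constant $1$.

Every rule has at most $q^b$ allowed assignments. They can be listed in logarithmic space without running the program.

**Lemma A.1.** *If the program accepts, the true values are allowed by every rule. If it rejects, every axiom is nonnegative on the pattern of every assignment allowed by its rule.*

*Proof.* The true values always satisfy rules 1–4, and they satisfy rule 5 exactly when the program accepts.

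The line axioms and the last fingerprint axiom hold because distinct univariate polynomials of degree less than $b$ agree on fewer than $b$ points. Here the points $\iota(z,\rho)$ are distinct, since all $z$ with $y\in\mathrm{path}(z)$ are successors of one hub. The other fingerprint axioms and the gate axiom hold because true inputs to (2) or (1) give a true output. The input axiom is immediate. If the program rejects, the value $1$ at $(T,o)$ is not the true one, so $Z_{T,o}=0$. ∎

### A.2 A Short Refutation

We regard polynomials in the variables $Z_\alpha$ as real functions on the Boolean cube. A *term* is a product of literals $Z_\alpha$ and $\bar Z_\alpha$. A *test* is a term multiplied by a specified axiom. We write $P\preceq Q$ if $Q-P$ is a nonnegative linear combination of tests. This relation is transitive, and it is preserved by nonnegative combinations and by multiplication with a term.

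A pointwise inequality $P\le Q$ is called a *tautology*. It implies $P\preceq Q$: if $Q-P$ involves $k$ variables, expand it in the $2^k$ terms that fix all of them. Our aim is to derive $1\preceq0$ using few and short tests. We give the derivation first and count the tests in Proposition A.5. All expectations below are uniform averages of polynomials.

**Lemma A.2 (Sampling).** *For every time $t$ and point $p$, we have $\mathbb E_r[\bar Z_{t,p}Z_{t,r}]\preceq\eta$.*

*Proof.* Let $p_j$ take its first $j$ coordinates from $r$ and the rest from $p$, so $p_0=p$ and $p_m=r$. Summing the tautologies
$$\bar Z_{t,p}Z_{t,p_j}\le\bar Z_{t,p}Z_{t,p_{j-1}}+\bar Z_{t,p_{j-1}}Z_{t,p_j}$$
gives $\bar Z_{t,p}Z_{t,r}\preceq\sum_{j=1}^m\bar Z_{t,p_{j-1}}Z_{t,p_j}$. Given $p_{j-1}$, the point $p_j$ is uniform on an axis-parallel line through it. By the line axiom, the conditional average of the $j$-th summand is $\preceq(b/q)\bar Z_{t,p_{j-1}}\preceq b/q$. ∎

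We now define the search. For a non-root node $y$, let
$$f_y(r)=\bar Z_{e(y),r}L_y(r).$$
This term says that $y$ is the first among its siblings whose right endpoint has a false value at $r$.

A *seed* is a pair $\sigma=(r,\boldsymbol\rho)\in\mathbb F^m\times[R]^J$. Define terms $w_v(\sigma)$, starting from $w_{\rm root}=1$. If $y$ is not a hub and has parent $v$, let
$$w_y(\sigma)=w_v(\sigma)f_y(r).$$
If $z$ is a hub of depth $gj$ and a successor of $u$, let
$$w_z(\sigma)=w_u(\sigma)\prod_{y\in\mathrm{path}(z)}\bar Z_{e(y),r}\,Z_{y,z,\boldsymbol\rho[j],r}.$$
Thus, at each hub, the last $g$ products $L_y$ are replaced by fingerprints. For a hub $u$, the term $w_u$ has at most $2D$ literals. Put $M_v=\mathbb E_\sigma[w_v(\sigma)]$.

**Lemma A.3 (Total weight).** *For every depth $d$, we have $\sum_{v\text{ of depth }d}M_v\preceq2$.*

*Proof.* Fix a non-leaf hub $u$ of depth $g(j-1)$, and drop the seed from the notation. The children $y$ of any node satisfy the tautology $\sum_yf_y\le1$. Applying it level by level gives
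$$\sum_{v\ i\text{ levels below }u}w_v\preceq w_u\quad(0\le i<g),\qquad\sum_zw_u\prod_{y\in\mathrm{path}(z)}f_y\preceq w_u,\tag{3}$$
where $z$ ranges over the successors of $u$. Nothing in (3) depends on $\rho=\boldsymbol\rho[j]$.

For a successor $z$, consider the first $y\in\mathrm{path}(z)$ with $L_y=0$, if there is one. This gives the tautology
$$\prod_{y}\bar Z_{e(y),r}Z_{y,z,\rho,r}\ \le\ \prod_yf_y+\sum_y\Big(\prod_{y'\text{ above }y}f_{y'}\Big)(1-L_y)Z_{y,z,\rho,r},$$
where $y$ and $y'$ range over $\mathrm{path}(z)$. Multiply by $w_u$, sum over $z$, and average over $\rho$.

By (3), the first products contribute $\preceq w_u$. A node $y$ with parent $v$ contributes
$$\frac1R\,w_v(1-L_y)\sum_{z,\rho}Z_{y,z,\rho,r}\ \preceq\ \frac bR\,w_v(1-L_y)\ \preceq\ \frac bR\,w_v,$$
by the last fingerprint axiom. Each parent has $b$ children and the parents occupy $g$ levels. So (3) bounds these contributions in total by $(gb^2/R)\,w_u$.

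Since $gb^2/R\le1/(2J)$, we obtain $\sum_zM_z\preceq(1+\frac1{2J})M_u$. The claim for the depths of hubs follows by induction, as $(1+\frac1{2J})^J\le2$. For the other depths it follows from (3). ∎

Next, let $G_v(r)=Z_{s(v),r}\bar Z_{e(v),r}$. This term says that the value at $r$ is true at the start of $v$ and false at its end. For three independent seeds $\sigma_i=(r_i,\boldsymbol\rho_i)$, define
$$\Phi_v=\mathbb E\Big[\prod_{i=1}^3w_v(\sigma_i)G_v(r_i)\Big].$$

**Lemma A.4 (Three searches agree).** *We have $1-3\eta\preceq\Phi_{\rm root}$. Moreover, every node $v$ satisfies*
$$\Phi_v\preceq\sum_{y\text{ child of }v}\Phi_y+3b\eta\,M_v,\tag{4}$$
*where the sum is empty for a leaf.*

*Proof.* *The root.* Use the tautology
$$1-\prod_iG_{\rm root}(r_i)\le\sum_i\big(\bar Z_{0,r_i}+Z_{T,o}+\bar Z_{T,o}Z_{T,r_i}\big).$$
The first two summands are $\preceq0$ by the input and output axioms. The third has average $\preceq\eta$ by Lemma A.2.

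*An internal node.* Let $y$ range over the children of $v$, and read the indices $i$ modulo $3$. We claim the tautology
$$\prod_iG_v(r_i)\le\sum_y\prod_if_y(r_i)G_y(r_i)+\sum_y\sum_i\bar Z_{e(y),r_i}Z_{e(y),r_{i+1}}.\tag{5}$$
Suppose that the left side is $1$ and the double sum is $0$. Then the three variables $Z_{e(y),r_i}$ are equal for each child $y$, and they are $0$ for the last child. The first child for which they are $0$ has $f_y(r_i)=G_y(r_i)=1$ for all $i$. This proves (5).

Multiply (5) by $\prod_iw_v(\sigma_i)$ and average. In the summand $(y,i)$ of the double sum, use the tautology $w_v(\sigma_i)w_v(\sigma_{i+1})\le1$. What remains is
$$\mathbb E\big[w_v(\sigma_{i+2})\,\bar Z_{e(y),r_i}Z_{e(y),r_{i+1}}\big]\preceq\eta M_v.$$
This follows from Lemma A.2, because $r_{i+1}$ is independent of $r_i$ and $\sigma_{i+2}$. There are $3b$ such summands.

It remains to treat the first sum in (5). If the children of $v$ are not hubs, it gives exactly $\sum_y\Phi_y$. Otherwise, let $z$ be a child of $v$, of depth $gj$ and a successor of the hub $u$. For any seed, with $\rho=\boldsymbol\rho[j]$ and $y$ now ranging over $\mathrm{path}(z)$, we have the tautology
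$$\prod_yf_y\le\prod_y\bar Z_{e(y),r}Z_{y,z,\rho,r}+\sum_yL_y\bar Z_{y,z,\rho,r}.$$
The last sum is $\preceq0$ by the fingerprint axioms. Multiplying by $w_u$ gives $w_vf_z\preceq w_z$. Applying this to one seed at a time bounds the contribution of $z$ by $\Phi_z$.

*A leaf $v=[t-1,t]$.* Dropping factors gives $\Phi_v\preceq\mathbb E[w_v(\sigma_3)G_v(r_1)]$. Now use the tautology
$$G_v(r)\le\bar Z_{t,r}Z_{t-1,r}\prod_{i=1}^3Z_{t-1,a_t^i}+\sum_{i=1}^3\bar Z_{t-1,a_t^i}Z_{t-1,r}.$$
The gate axiom and Lemma A.2 give $\Phi_v\preceq3\eta M_v\preceq3b\eta M_v$. ∎

The *monomials* of a test are those obtained by multiplying it out and reducing with $Z_\alpha^2=Z_\alpha$. We identify a monomial with its set of atoms.

**Proposition A.5 (Short refutation).** *A list $\mathcal I$ of tests with the following properties can be generated in logarithmic space.*

1. *The ratio $|\mathcal I|/T$ is small.*
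2. *The term and the monomials of each test have $O(\ell/\log\ell)$ variables. Each test has $T^{o(1)}$ monomials, with coefficients of magnitude at most $T^{o(1)}$.*
3. *Each monomial occurs in a small number of tests.*
4. *There is an identity $-1=\sum_{\varphi\in\mathcal I}\lambda_\varphi\varphi$ with $0\le\lambda_\varphi\le T^{o(1)}$.*

*Proof.* *The list.* The *times* of a hub $u$ are the endpoints of $u$ and of the nodes at most $g$ levels below it. Given a set $P$ of at most six points of $\mathbb F^m$, the *local atoms* of $u$ are the cells at these times and the fingerprints belonging to successors of $u$, in both cases with their point in $P$. There are $\ell^{O(g)}$ of them.

The *local axioms* of $u$ are the constant $1$, the line axioms at its times, and the fingerprint axioms of the nodes $1,\dots,g$ levels below it. For a leaf $[t-1,t]$ we add the gate axioms of step $t$. For the root we add the input and output axioms.

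A test is *attached* to $u$ if its axiom is local and, for some seeds $\sigma_1,\sigma_2,\sigma_3$ and some $P$:

- its term involves only atoms of $w_u(\sigma_1),w_u(\sigma_2),w_u(\sigma_3)$ and at most $6gb$ local atoms; and
- unless $u$ is the root, its term contains the positive literal of a fingerprint belonging to $u$.

Let $\mathcal I$ list the attached tests of all hubs, with repetitions allowed. For one hub, the number of choices is at most
$$(q^mR^J)^3\cdot q^{6m}\cdot3^{6D}\cdot\ell^{O(g^2b)}\cdot\ell^{O(g)}q^m .$$
The factors count the seeds, the set $P$, the two groups of literals, and the axiom. This number is small, and there are at most $2T$ hubs, which proves (1). Each choice is described by $O(\ell)$ bits, so the list can be generated in logarithmic space.

*Monomials.* A term has at most $6D+6gb=O(\ell/\log\ell)$ literals. An axiom has degree at most $b+1$, and its integer coefficients have total magnitude at most $4q$. This proves (2).

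Every monomial of a test attached to a non-root hub $u$ contains a fingerprint belonging to $u$. A given monomial can therefore occur at only $O(\ell)$ hubs, which proves (3).

*The identity.* Sum (4) over all nodes and apply Lemma A.3 at each depth:
$$1-3\eta\preceq\Phi_{\rm root}\preceq3b\eta\sum_vM_v\preceq6b\eta(D+1).$$
Since $1-3\eta-6b\eta(D+1)\ge1/2$, rescaling expresses $-1$ as a nonnegative combination of tests.

To see that these tests are in $\mathcal I$, charge the following steps to a hub $u$: the step of Lemma A.3 at $u$, and the proof of (4) at $u$ and at the nodes fewer than $g$ levels below it. Charge the first claim of Lemma A.4 and all comparisons of constants to the root.

In every step charged to $u$, the axiom or tautology is multiplied by a term with an intact factor $w_u(\sigma)$. This supplies the required positive literal. Every axiom used is local. Every other literal concerns an atom of some $w_u(\sigma_i)$ or a local atom. A single test uses at most six points: those of the seeds, together with three points from Lemma A.2 or three registers. It uses at most $3(gb+g+1)\le6gb$ local atoms, the largest case being the replacement of $w_vf_z$ by $w_z$. So all these tests are attached to $u$.

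Finally, for fixed values of the averaged indices, the steps charged to $u$ make $\ell^{O(g)}$ uses of axioms and tautologies, with multipliers at most $\ell^{O(g)}$. This includes the reuse of Lemma A.3 at $D+1$ depths. Each tautology has $O(\ell/\log\ell)$ variables and values at most $\ell^{O(g)}$. Averaging does not increase the sum of the coefficients. The coefficients charged to $u$ therefore sum to at most $\ell^{O(g)}2^{O(\ell/\log\ell)}=T^{o(1)}$, which proves (4). ∎

### A.3 From the Refutation to a Game

**Theorem A.6 (Detailed Version of Theorem 3.1).** *For every $\gamma>0$ there are a constant $C\ge1$ and a logspace algorithm with the following property. Given a program of length $T$ with $S$ registers, it outputs a rational matrix $\mathbf U$ whose columns have $\ell_1$-norm at most $1$. With $N=CT^\gamma S^C$:*

1. *If the program accepts, then $\mathbf Ux=0$ for some $x\in\Delta$.*
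2. *If it rejects, then every $x\in\Delta$ satisfies*
$$\|\mathbf Ux\|_1\ge\frac1{NT}\qquad\text{and}\qquad\|\mathbf Ux\|_2\ge\frac1{NT^{3/2}}.$$

*Proof.* *The linear system.* Take $\mathcal I$ from Proposition A.5 and let $k=|\mathcal I|$. A *local assignment* $\xi$ of a test $\varphi$ gives field values to the atoms of its term and of its rule, in a way that the rule allows. Since $\log q=O(g\log\ell)$, a test has at most $q^{b+O(\ell/\log\ell)}=T^{O(g)}$ local assignments.

Introduce a variable $\mu(\varphi,\xi)$ for each such pair. For a monomial $Q$ of $\varphi$ and $\beta\in\mathbb F^Q$, write
$$\mu_\varphi(Q,\beta)=\sum_{\xi:\ \xi|_Q=\beta}\mu(\varphi,\xi).$$
Impose the equations
$$\sum_\xi\mu(\varphi,\xi)=1\quad\text{for each }\varphi\in\mathcal I,\tag{6}$$
$$\mu_\varphi(Q,\beta)-\mu_{\varphi'}(Q,\beta)=0\quad\text{for each monomial }Q\text{ common to }\varphi,\varphi'\text{ and each }\beta\in\mathbb F^Q.\tag{7}$$
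Write this system as $\mathbf C\mu=h$. It has polynomial size and can be generated in logarithmic space.

By parts 2 and 3 of Proposition A.5, each test takes part in a small number of triples $(\varphi,\varphi',Q)$. A variable occurs in at most one equation per triple. Hence the largest $\ell_1$-norm $\kappa$ of a column of $\mathbf C$ is small.

Call an equation *critical* if it is of the form (6), or of the form (7) with $\beta$ equal to the true values $\beta_Q^*$. The number of critical equations is $k$ times a small quantity. The reduction does not need to know which they are.

*Soundness.* Suppose that the program rejects. Let $\mu\ge0$, and let $E$ be the sum of the absolute residuals of the critical equations. For each monomial $Q$ occurring in $\mathcal I$, choose a test $\varphi_Q$ containing it. Set $\omega(Q)=\mu_{\varphi_Q}(Q,\beta_Q^*)$, and extend $\omega$ linearly. The constant monomial occurs at the root, and (6) gives $\omega(1)\ge1-E$.

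If $\varphi=\sum_Qc_{\varphi,Q}Q$, then Lemma A.1 gives
$$\sum_Qc_{\varphi,Q}\,\mu_\varphi(Q,\beta_Q^*)=\sum_\xi\mu(\varphi,\xi)\,\varphi(\text{pattern of }\xi)\ge0.$$
Therefore
$$\omega(\varphi)\ge-\sum_Q|c_{\varphi,Q}|\,\big|\mu_\varphi(Q,\beta_Q^*)-\mu_{\varphi_Q}(Q,\beta_Q^*)\big|.$$
As $(\varphi,Q)$ varies, the differences on the right are residuals of distinct critical equations. Applying $\omega$ to the identity in Proposition A.5 gives $-\omega(1)\ge-T^{o(1)}E$. We conclude that
$$E\ge T^{-o(1)}.\tag{8}$$

*The matrix.* Define
$$\mathbf U=\frac1{\kappa+1}\Big(\mathbf C-\frac1k\,h\mathbf 1^\top\Big).$$
Its columns have $\ell_1$-norm at most $1$, because $\|h\|_1=k$. For $x\in\Delta$,
$$\mathbf Ux=\frac{\mathbf C(kx)-h}{k(\kappa+1)}.$$
If the program accepts, put mass $1/k$ on the true local assignment of each test. Then $kx$ satisfies (6) and (7), so $\mathbf Ux=0$.

If it rejects, apply (8) to $\mu=kx$. The critical coordinates of $\mathbf Ux$ have $\ell_1$-norm at least $T^{-o(1)}/(k(\kappa+1))$. By Cauchy–Schwarz, their $\ell_2$-norm is at least this quantity divided by the square root of their number. Since $k/T$ and $\kappa$ are small, both claimed bounds hold with a small quantity in place of $N$.

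Now choose $g$ with $C_0/g\le\gamma/2$. The remaining factor $T^{\gamma/2}$ absorbs the polylogarithmic padding of the length, and $C$ absorbs the extra register. The finitely many short programs are handled by outputting the $1\times1$ matrix $0$ or $1$. ∎

**Corollary A.7.** *In the setting of Theorem A.6, one can compute in logarithmic space a matrix game whose value is $0$ if the program accepts, and at least $1/(NT^{3/2})$ otherwise.*

*Proof.* Add zero rows to $\mathbf U$ until their number $d$ is a power of two. Let $\mathbf H$ be the $d\times d$ Sylvester–Hadamard matrix, and let $\mathbf A$ consist of the rows of $\mathbf{HU}$ and of $-\mathbf{HU}$. Its entries lie in $[-1,1]$ by the bound on the columns of $\mathbf U$. Its value is $\min_{x\in\Delta}\|\mathbf{HU}x\|_\infty$, and
$$\|\mathbf{HU}x\|_\infty\ge d^{-1/2}\|\mathbf{HU}x\|_2=\|\mathbf Ux\|_2 .\qquad∎$$

*Proof of Theorem 3.2.* We may assume that $c$ is rational. Take $\gamma=c/4$, and enlarge $C$ so that the game has bit length $n=O(T^C)$. Choose $\delta>0$ with $C\delta\le c/4$.

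For programs with $S\le T^\delta$ we have $N\le CT^{c/2}$. By Corollary A.7, approximating the value to an accuracy $\epsilon$ with $1/\epsilon=O(T^{3/2+c/2})$ decides acceptance. An algorithm as in the theorem would do this with work $\mathrm{poly}(T)$ and depth
$$O\big(T^{c/4+(3/2+c/2)(2/3-c)}\big)=O\big(T^{1-c/4}\big)=O\big(T^{1-\delta}\big).$$
The reduction adds polylogarithmic depth, so this contradicts Hypothesis 2.2. ∎

## B Proofs from Section 3.2: A Matching Algorithm

We first apply von Neumann's symmetrization. Define a skew-symmetric matrix on pairs consisting of a row and a column of $\mathbf A$:
$$\mathbf K_{(i,j),(i',j')}=\tfrac12(\mathbf A_{i'j}-\mathbf A_{ij'}).$$
Its entries lie in $[-1,1]$, and we may assume that its dimension $d$ is at least $2$. If $\pi\in\Delta$ has row marginal $y$ and column marginal $x$, then $(\mathbf K\pi)_{(i,j)}=\frac12((\mathbf A^\top y)_j-(\mathbf Ax)_i)$. So if $\mathbf K\pi\ge-\epsilon\mathbf 1$, then $(x,y)$ is a $2\epsilon$-equilibrium.

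After decreasing $\epsilon$ by a constant factor, assume that $\Lambda=\epsilon^{-1/3}$ is a positive integer. For $Y\in\mathbb R^d_{\ge0}$, let
$$\Gamma(Y)=\log\sum_i\exp\big(-(\mathbf KY)_i\big)-\epsilon\|Y\|_1 .$$
This function is $2$-Lipschitz in $\ell_1$, and $\Gamma(0)=\log d$. If $\Gamma(Y)\le0$, then $Y\ne0$ and $\pi=Y/\|Y\|_1$ satisfies $\mathbf K\pi\ge-\epsilon\mathbf 1$. It therefore suffices to decrease $\Gamma$ by $\Omega(\Lambda^{-2})$ in polylogarithmic depth.

Fix $Y$, and let $p\in\Delta$ be proportional to $\exp(-\mathbf KY)$. Exponentials and the product $\circ$ act entrywise.

**Lemma B.1 (A good step exists).** *There are a multiple $\lambda\in[0,\Lambda]$ of $1/(512\Lambda^3)$ and a vector $z$ with $z=p\circ\exp(-\lambda\mathbf Kz)$ such that*
$$\|z\|_1\le1,\qquad\lambda\|z-p\|_1\le\tfrac14,\qquad\Gamma(Y+\lambda z)\le\Gamma(Y)-\frac1{128\Lambda^2}.$$

*Proof.* Let $z$ solve the equation for some $\lambda\ge0$, and put $s=\|z\|_1$. Skew-symmetry gives $\sum_iz_i\log(z_i/p_i)=0$. Hence
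$$1-s=\sum_i\Big(z_i\log\frac{z_i}{p_i}-z_i+p_i\Big)\ge\sum_i(\sqrt{z_i}-\sqrt{p_i})^2 .$$
So $s\le1$, and Cauchy–Schwarz gives $1-s\ge\|z-p\|_1^2/4$. Consequently,
$$\Gamma(Y+\lambda z)-\Gamma(Y)=\log s-\epsilon\lambda s\le-\tfrac14\|z-p\|_1^2-\epsilon\lambda s.\tag{9}$$

The equation $\log z-\log p+\lambda\mathbf Kz=0$ has Jacobian $\mathrm{diag}(z)^{-1}+\lambda\mathbf K$, which is invertible because its symmetric part is positive definite. Its solutions satisfy $\|\log z-\log p\|_\infty\le\lambda$. So $z(0)=p$ extends to a smooth curve of solutions $z(\lambda)$ for all $\lambda\ge0$. Differentiating and taking the inner product with $\dot z$ gives
$$\|\dot z\|_1^2\le\sum_i\dot z_i^2/z_i=-\langle\dot z,\mathbf Kz\rangle\le\|\dot z\|_1 .$$
Thus $\|\dot z\|_1\le1$, and $\lambda\mapsto\Gamma(Y+\lambda z(\lambda))$ is $4\Lambda$-Lipschitz on $[0,\Lambda]$.

Let $\lambda^*$ be the first point of $[0,\Lambda]$ with $\|z(\lambda)-p\|_1=1/(4\Lambda)$, or $\Lambda$ if there is none. In the first case, (9) shows that $\Gamma$ decreases by at least $1/(64\Lambda^2)$ at $\lambda^*$. In the second case $s\ge3/4$, and the decrease is at least $3/(4\Lambda^2)$. Rounding $\lambda^*$ down to the grid loses at most $1/(128\Lambda^2)$ and keeps $\|z-p\|_1\le1/(4\Lambda)$. ∎

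**Lemma B.2 (A good step can be computed).** *Given $\lambda$ from Lemma B.1, the vector $z$ can be found within $\ell_1$-error $2\cdot3^{-k}$ using $k$ linear solves.*

*Proof.* Let $\tilde z=p\circ\exp(-\lambda\mathbf Kp)$ and $\mathbf Z=\mathrm{diag}(\tilde z)$. Then $z=\tilde z\circ\exp(u)$ for $u=-\lambda\mathbf K(z-p)$. We have $\|u\|_\infty\le1/4$, and hence $\|\tilde z\|_1\le e^{1/4}$.

Let $\psi(a)=e^{\bar a}-1-\bar a$, where $\bar a$ is $a$ clipped to $[-1/4,1/4]$. This function is $\frac13$-Lipschitz, and $z=\mathbf Z(\mathbf 1+u+\psi(u))$. So $u$ is a fixed point of the iteration
$$(\mathbf I+\lambda\mathbf{KZ})\,u^{k+1}=-\lambda\mathbf K\big(\tilde z-p+\mathbf Z\psi(u^k)\big),\qquad u^0=0.$$
The matrix $\mathbf B=\lambda\mathbf Z^{1/2}\mathbf K\mathbf Z^{1/2}$ is skew-symmetric. Therefore $(\mathbf I+\mathbf B)^{-1}$ and $(\mathbf I+\mathbf B)^{-1}\mathbf B$ have spectral norm at most $1$. Subtracting the fixed-point equation gives
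$$\mathbf Z^{1/2}(u^{k+1}-u)=-(\mathbf I+\mathbf B)^{-1}\mathbf B\,\mathbf Z^{1/2}\big(\psi(u^k)-\psi(u)\big).$$
It follows that $\|\mathbf Z^{1/2}(u^k-u)\|_2\le3^{-k}$. By Cauchy–Schwarz, the vector $\mathbf Z(\mathbf 1+u^k+\psi(u^k))$ is within $\frac43e^{1/8}3^{-k}\le2\cdot3^{-k}$ of $z$ in $\ell_1$. ∎

*Proof of Theorem 3.3.* Start from $Y=0$. In each round, run the iteration of Lemma B.2 for $k=O(\log(2\Lambda))$ steps, in parallel for all $O(\Lambda^4)$ grid values of $\lambda$. Clip the entries of each result to $[0,1]$, which cannot increase its error, and round them to $O(\log(d/\epsilon))$ bits. Call the result $\hat z_\lambda$. Replace $Y$ by the candidate $Y+\lambda\hat z_\lambda$ with the least value of $\Gamma$, evaluated to within a sufficiently small constant times $\Lambda^{-2}$.

By the two lemmas, each round decreases $\Gamma$ by at least $1/(256\Lambda^2)$. So $\Gamma(Y)\le0$ after $\lceil256\Lambda^2\log d\rceil=O(\epsilon^{-2/3}\log d)$ rounds.

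The entries of $Y$ stay polynomially bounded. The entries of $p$ and $\tilde z$ therefore lie between $2^{-\mathrm{poly}(n/\epsilon)}$ and $2^{\mathrm{poly}(n/\epsilon)}$, and the inverted matrices have condition number at most $2^{\mathrm{poly}(n/\epsilon)}$. Polynomially many bits of precision thus suffice within a round. At that precision, arithmetic, these exponentials and logarithms, and matrix inversion (Csanky, 1976) take polynomial work and polylogarithmic depth. ∎

## C Proofs from Section 3.3: Linear Separation and Box-Simplex Games

*Proof of Theorem 3.4.* Choose $\gamma$, $C$ and $\delta$ as in the proof of Theorem 3.2, and let $\mathbf U$ be the matrix of Theorem A.6.

For the first part, let the vectors $u_j$ be the columns of $\mathbf U$. They lie in the Euclidean unit ball, and the minimax theorem gives
$$\max_{\|w\|_2\le1}\min_j\langle w,u_j\rangle=\min_{x\in\Delta}\|\mathbf Ux\|_2 .$$
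If the program rejects, the vectors have margin $\epsilon$ with $1/\epsilon=O(T^{3/2+c/2})$. If it accepts, they have no strict separator. So we can decide acceptance by running the separation circuit with this $\epsilon$ and checking its output in polylogarithmic depth. As before, the total depth is $O(T^{1-\delta})$.

For the second part, the box-simplex game with matrix $\mathbf U$ has value $\min_{x\in\Delta}\|\mathbf Ux\|_1$. An accuracy with $1/\epsilon=O(T^{1+c/2})$ therefore decides acceptance. The resulting depth is
$$O\big(T^{c/4+(1+c/2)(1-c)}\big)=O\big(T^{1-c/4}\big)=O\big(T^{1-\delta}\big).$$
In both cases the work is $\mathrm{poly}(T)$, contradicting Hypothesis 2.2. ∎
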